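# Compact Bonnet pairs of every positive genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus at least two, we construct two non-congruent smooth immersions of the closed orientable surface into ℝ³ with the same metric and the same mean curvature. Such pairs were previously known only in genus one. We also show that the two members of a compact Bonnet pair are never both embedded.

## 1. Introduction

A *Bonnet pair* consists of two smooth immersions $f^\pm:M\to\mathbb R^3$ of a connected oriented surface that have the same metric and mean curvature function but are not congruent, that is, do not differ by an isometry of ℝ³. The global Bonnet problem asks which closed surfaces carry such pairs. The following is known.

- Lawson and Tribuzy [LT] proved that there are none in genus zero. They also proved that a closed oriented Riemannian surface has at most two non-congruent isometric immersions with a given non-constant mean curvature.
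- Kamberov, Pedit and Pinkall [KPP] described Bonnet pairs locally by isothermic surfaces, and asked whether a compact embedded surface can have a Bonnet partner.
- Bobenko, Hoffmann and Sageman-Furnas [BHS] constructed the first compact Bonnet pairs, which are immersed analytic tori. Existence in genus greater than one is recorded as open in [SV, Remark 18].
- Hijazi and Montiel [HM] proved rigidity of mean-convex embedded surfaces among immersions inducing the same spin structure.

**Theorem A.** For every $n\ge1$, the closed orientable surface $M$ of genus $n+1$ carries a $C^\infty$ Bonnet pair $f^\pm$ with non-constant mean curvature. Moreover:

1. $f^+$ is not congruent to $f^-\circ\varphi$ for any diffeomorphism $\varphi$ of $M$;
2. neither immersion factors through a non-trivial covering.

So a closed orientable surface carries a Bonnet pair if and only if it is not a sphere.

**Theorem B.** Let $f^\pm$ be a Bonnet pair on a closed surface, with $f^+$ an embedding. Then $f^-$ is not an embedding, and it is not regularly homotopic to $f^+$.

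Our examples are not analytic. We do not decide whether exactly one member of a pair can be embedded, or whether the mean curvature can be constant.

**Method.** Cho, Leschke and Ogata [CLO] close up discrete isothermic surfaces by viewing curvature lines as polarised curves and solving the monodromy problem on a single curve. We also use polarised curves to express the periods of the construction in [KPP]. The reflection principle reduces all periods to conditions on two curvature lines and one transversal arc. We then solve the Gauss–Codazzi equations together with these conditions, by folding a planar solution along thin rims. Fundamental pentagons were used for minimal surfaces in [BHeS].

## 2. The surface and the equations

Identify ℝ³ with the imaginary quaternions, and the horizontal plane $\operatorname{span}(e_1,e_2)$ with ℂ. Write $[V]\in\mathbb C$ for the horizontal part of a vector $V$. With $z=u+iv$, let
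$$L=[-1,1]^2\setminus(0,1]^2,\qquad P=0,\qquad Q=-1-i.$$
Thus $L$ consists of a central, an upper and a right unit square. Put $\alpha=\pi/2n$. Assign to each edge a mirror plane through the origin of ℝ³:

| Edge | Normal of its mirror |
|---|---|
| walls $W_1=\{0\}\times[0,1]$ and $W_2=[0,1]\times\{0\}$ | $e_2$ |
| rims $R_1=[-1,0]\times\{1\}$ and $R_2=\{1\}\times[-1,0]$ | $e_3$ |
| left edge $u=-1$ | $e^{i\alpha}$ |
| bottom edge $v=-1$ | $ie^{i\alpha}$ |

The reflections generate a group $G\subset O(3)$ of order $8n$. Form $M$ from $G\times L$ by identifying $(\gamma,z)$ with $(\gamma\sigma,z)$ whenever $z$ lies on an edge with reflection $\sigma$.

Four copies of $L$ meet at each of the five convex corners, and two meet at $P$. Near $P$ we use the coordinate $w=(z/i)^{2/3}$, with $0\le\arg w\le\pi$ on $L$. Elsewhere we use $z$, continued by reflection. Then $M$ is a closed connected surface with a conformal structure, oriented by $\det\gamma$. Its Euler characteristic is $8n(1-\frac52+\frac54)=-2n$, so its genus is $n+1$.

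Let $M^\circ$ be $M$ without the copies of $P$. Scalar functions on $L$ are identified with $G$-invariant functions on $M$, and $C^1_G$ is the space of invariant $C^1$ functions. Call an invariant $\omega\in C^1(M^\circ)$ *admissible* if $\omega-\frac13\log|z|$ is $C^1$ in $w$ near $P$. Admissible functions form an affine space over $C^1_G$ and have zero normal derivative on the edges. Uniformly on bounded sets of this space,
$$|\nabla(\omega-\tfrac13\log|z|)|\le C|z|^{-1/3}.\tag{1}$$
Here $\nabla$ and $\Delta$ refer to $(u,v)$.

The Gauss–Codazzi equations of an isothermic surface are
$$\Delta\omega=-kl,\qquad k_v=l\omega_v,\qquad l_u=k\omega_u.\tag{2}$$
They are the integrability conditions for an orthonormal frame $X,Y,N=X\times Y$ with
$$dX=(\omega_u dv-\omega_v du)Y+kN\,du,\qquad dY=-(\omega_u dv-\omega_v du)X+lN\,dv.\tag{3}$$
Define vector functions $F,F^*,B,J$ and a real function $D$, all vanishing at $P$, by
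$$\begin{gathered}dF=e^\omega(X\,du+Y\,dv),\qquad dF^*=e^{-\omega}(X\,du-Y\,dv),\\ dB=F\times dF^*,\qquad dD=\langle F,dF^*\rangle,\\ dJ=F\,dF^*F=|F|^2dF^*-2\langle F,dF^*\rangle F.\end{gathered}\tag{4}$$
The first two forms are closed by (3). The others are closed because $dF\wedge dF^*=dF^*\wedge dF=0$ as quaternionic forms.

## 3. Reduction of the periods to three curves

Let $p:(0,1)\to\mathbb C$ satisfy $p,1/p\in L^1$, and let $\mu\in\mathbb C\setminus\{0\}$. We regard $p$ as the velocity of a plane curve polarised by $\mu\,dt^2$. Solve
$$g'=p,\qquad x'=\mu/p,\qquad y'=gx',\qquad m'=g^2x'$$
with zero initial values, and put $\Pi_\mu(p)=(g,x,y,m)(1)\in\mathbb C^4$. This is a continuous polynomial in $(p,1/p)\in L^1\times L^1$.

If $F=g$ and $F^*=\bar x$ along a curve from $P$, in a plane identified with ℂ and with oriented normal $\nu$, then (4) gives
$$D=\operatorname{Re}y,\qquad B=-(\operatorname{Im}y)\,\nu,\qquad J=-m.\tag{5}$$

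**Lemma 1.** Suppose $p(t)\sim p_0t^{1/3}$ as $t\to0$, with $p_0\neq0$. There are real $\chi_1,\dots,\chi_4\in C_c^\infty(0,\frac12)$ such that the vectors $\frac{d}{ds}\big|_{s=0}\Pi_\mu(pe^{s\chi_j})$ form a complex basis of $\mathbb C^4$.

*Proof.* The derivative in the direction $\chi$ is
$$\int_0^1\chi\cdot\big(p,\ -x',\ (x(1)-x)p-gx',\ 2(y(1)-y)p-g^2x'\big)\,dt.$$
The four kernels span the same space as $p$, $x'$, $xp+gx'$ and $2yp+g^2x'$. These are asymptotic to
$$p_0t^{1/3},\qquad(\mu/p_0)t^{-1/3},\qquad\tfrac94\mu t,\qquad\tfrac{21}{16}\mu p_0t^{7/3},$$
so they are linearly independent on $(0,\frac12)$. ∎

Let $\omega$ be admissible, and let $k,l$ be integrable along the diagonal $z=tQ$, $0\le t\le1$. Without assuming (2), integrate (3) and (4) along the diagonal, starting from $X=e^{-i\pi/4}$, $Y=iX$. The coefficients are integrable by (1), since $\frac13\log|z|$ contributes nothing to (3) along a ray. Define
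$$\Theta(\omega,k,l)=\big([F],\ \overline{[F^*]},\ D-iB_3,\ -[J],\ \langle X,ie^{i\alpha}\rangle\big)(Q)\in\mathbb C^4\times\mathbb R=\mathbb R^9.$$
Also write $\omega_1(t)=\omega(0,t)$ and $\omega_2(t)=\omega(t,0)$.

**Proposition 2.** Let $(\omega,k,l)$ be a smooth invariant solution of (2) on $M^\circ$, with $\omega$ admissible and $k=l=0$ near $P$. Put $\phi_1(t)=\int_0^tl(0,v)\,dv$ and $\phi_2(t)=\int_0^tk(u,0)\,du$. Suppose that $\Theta(\omega,k,l)=0$ and
$$\phi_j(1)=\frac\pi2,\qquad\operatorname{Im}\Pi_1(e^{\omega_j+i\phi_j})=0\qquad(j=1,2).\tag{6}$$
Then $F,F^*,B,D,J$ extend smoothly from $L$ to $M$, and $F^*$ is an immersion.

*Proof.* Near $P$ we have $\omega=\frac13\log|z|+\operatorname{Re}h(w)$, with $h$ holomorphic and real on ℝ. Our normalisation of the frame gives $N=e_3$ and $F_u=-i(z/i)^{1/3}e^h$ there. Hence
$$dF=\tfrac32we^h\,dw,\qquad d\overline{F^*}=-\tfrac32e^{-h}\,dw.\tag{7}$$
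By (3), $X$ is constant on each edge $u=\text{const}$, and $Y$ on each edge $v=\text{const}$. We claim that on every edge $F,F^*,J$ lie in the assigned mirror and $B$ is normal to it.

On $W_j$ the unit tangent of $F$ is $\cos\phi_j\,e_1+\sin\phi_j\,e_3$. Formula (5) applies in the plane $e_2^\perp$, with $p=e^{\omega_j+i\phi_j}$ and $\mu=\pm1$. This proves the claim on the walls. The sign of $\mu$ does not affect (6). So at the outer end of each wall, $F,F^*,J$ are multiples of $e_1$, $B=0$, and the tangent is $e_3$.

Consequently $Y=e_3$ on $R_1$ and $X=e_3$ on $R_2$. By (4), $F,F^*,J$ are horizontal and $B$ is vertical on both rims.

It follows that $X$ is horizontal on the left edge and $Y$ is horizontal on the bottom edge. Since $\Theta=0$, they equal $\pm e^{i\alpha}$ and $\pm ie^{i\alpha}$. The vectors $F,F^*,J$ are vertical at $Q$, so they stay in the assigned mirrors along these two edges, and $dB$ is normal to these mirrors. Integrating from the two rims gives
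$$B(Q)\in\operatorname{span}(e_3,e^{i\alpha})\cap\operatorname{span}(e_3,ie^{i\alpha})=\mathbb Re_3.$$
As $B_3(Q)=0$, we get $B(Q)=0$. This proves the claim.

On the copy $\{\gamma\}\times L$, define the five functions as $\gamma F$, $\gamma F^*$, $(\det\gamma)\gamma B$, $D$, $\gamma J$. By the claim they are well defined on $M$. Across an edge $v=\text{const}$ with reflection $\sigma$, the frame $(\sigma X,-\sigma Y,\sigma N)$, evaluated at the reflected point, solves (3) and agrees with the given frame on the edge. By uniqueness it is the smooth continuation. The other edges are treated in the same way. So the extensions are smooth and satisfy (4) on $M^\circ$. At the copies of $P$, smoothness and the immersion property follow from (7). ∎

## 4. A planar model

The next lemma is a Runge-type argument, as used for period problems of minimal surfaces. No boundary condition is imposed on the rims.

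**Lemma 3.** There are harmonic functions $\omega^\xi$ on $L\setminus\{P\}$, affine in $\xi\in\mathbb R^9$, with the following properties.

1. They are analytic up to the boundary away from $P$, and have zero normal derivative on all edges except the rims. Near $P$, $\omega^\xi-\frac13\log|z|$ is smooth in $w$.
2. The map $\Theta_0(\xi)=\Theta(\omega^\xi,0,0)$ vanishes at $0$, and $d\Theta_0(0)$ is invertible.
3. For $\xi=0$, the component $F_2$ is not identically zero on the diagonal.

*Proof.* Map $L$ conformally by $Z$ onto a rectangle $[-\ell,\ell]\times[0,\pi]$, sending the walls to the lower side and the rims to the vertical sides. By the symmetry $u\leftrightarrow v$, the diagonal goes to $[0,i\pi]$. The function $Z$ has a simple zero in $w$ at $P$, and $Z-i\pi$ has a double zero in $z$ at $Q$.

Let $\mathcal P$ be the space of real Laurent polynomials in $e^Z$. For $h\in\mathcal P$ and $\sigma\in\mathbb R$, put
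$$\Phi=-\frac{\sqrt{1+e^Z}}{dZ/dz}\,e^{\sigma Z+h},$$
with the root positive on the walls. This function is holomorphic and nowhere zero on $L\setminus\{P\}$, including at $Q$. Its argument is constant on each edge other than the rims, and is $-\pi/2$ on $W_1$. Thus $\log|\Phi|$ has property 1, and the corresponding planar solution has $F_u=\Phi$.

Fix $\sigma$ so that $\arg\Phi(Q)=\alpha$, a condition independent of $h$. The first four components of $\Theta$ are $\Pi_{2i}(p)$, where $p(t)=Q\Phi(tQ)$. Write $p=p^\circ e^h$.

Define $p_*(t)=it^{1/3}$ for $t<\frac12$, and extend it by $p_*(1-t)=-p_*(t)$. The associated functions $g,x,y,m$ retrace their paths, so $\Pi_{2i}(p_*)=0$.

By Fejér's theorem, $\mathcal P$ is uniformly dense among continuous complex functions on the diagonal with real end values. We use this twice.

First, apply Lemma 1 to $p_*$ and approximate the functions $\chi_j$ and $i\chi_j$. This gives $h_1,\dots,h_8\in\mathcal P$ such that $\Pi_{2i}(p_*e^{\sum\xi_jh_j})$ has invertible differential at $0\in\mathbb R^8$.

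Second, $(p,1/p)$ can be made arbitrarily close to $(p_*,1/p_*)$ in $L^1$. To see this, truncate the real part of the principal logarithm of $p_*/p^\circ$. Approximate the result boundedly almost everywhere by continuous functions vanishing at both ends, and approximate those uniformly by elements of $\mathcal P$. Dominated convergence applies at each step.

For such $p$, the map $\Pi_{2i}(pe^{\sum\xi_jh_j})$ has a nondegenerate zero close to $0$. Absorb this zero into $h$. Put $h_9=Z$ and
$$\omega^\xi=\log|\Phi|+\sum_{j=1}^9\xi_j\operatorname{Re}h_j.$$
The last component of $\Theta_0$ is $\sin\pi\xi_9$, which gives property 2. Property 3 holds because the primitive of $p_*$ is not real. ∎

## 5. The Codazzi equations

Let $I\times I'$ be a closed rectangle in one of the three unit squares, and let $(u_0,v_0)$ be one of its corners. Consider
$$k=a(u)+\int_{v_0}^vl\omega_v\,dv',\qquad l=b(v)+\int_{u_0}^uk\omega_u\,du'.\tag{8}$$
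Write $\|a\|_s=\sup|t|^s|a(t)|$.

**Lemma 4.** Let $s\in\{\frac38,\frac25\}$ and let $\omega$ be admissible. Suppose $a,b$ are continuous away from $0$ and have finite norms. Then (8) has a unique solution with $k$ continuous for $u\ne0$, $l$ continuous for $v\ne0$, and $|u|^sk$, $|v|^sl$ bounded. It satisfies
$$\sup|u|^s|k|+\sup|v|^s|l|\le C(\|a\|_s+\|b\|_s)$$
and depends continuously on $(\omega,a,b)$ in these norms. The constant is uniform in the rectangle and for $\omega$ in bounded sets.

*Proof.* Use the norm $\sup e^{-\Lambda(|u-u_0|+|v-v_0|)}\max(|u|^s|k|,|v|^s|l|)$. By (1),
$$|\omega_v|\le\frac{|v|}{3(u^2+v^2)}+C|v|^{-1/3},$$
and similarly for $\omega_u$. Also
$$\int_0^\infty\frac{v^{1-s}}{u^2+v^2}\,dv=\frac{\pi|u|^{-s}}{2\sin(\pi s/2)}.$$
So the integral operator in (8) has norm at most
$$\frac{\pi}{6\sin(\pi s/2)}+C\sup_v\int_{-1}^1e^{-\Lambda|v-t|}|t|^{-s-1/3}\,dt.$$
The first term is less than $0.95$. The second tends to $0$ as $\Lambda\to\infty$. The operator depends continuously on $\omega$, so the Neumann series gives all the assertions. ∎

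If the rectangle avoids $P$ and the data are continuous, uniqueness shows that this is the usual continuous solution given by Picard iteration.

## 6. Solving the full problem

We now construct data satisfying Proposition 2. We first choose $r>0$ small and then $\kappa>0$ small, and put $\varepsilon=\kappa^{3/4}$. Constants in $O(\cdot)$ are independent of $r$ and $\kappa$.

### 6.1. An approximate solution

Fix a smooth even $\beta_0\ge0$, supported in $[-1,1]$ and nonincreasing on $[0,1]$, with $\int_0^1\beta_0=\pi/2$. For $t\in[-1,1]$ put
$$\beta(t)=\frac1\kappa\beta_0\Big(\frac{1-t}\kappa\Big),\quad\phi(t)=\int_{-1}^t\beta,\quad\theta=\frac\pi2-\phi,\quad q(t)=\int_{-1}^t(1-\cos\phi).$$
The *layers* are $S_1=L\cap\{v\ge1-\kappa\}$ and $S_2=L\cap\{u\ge1-\kappa\}$.

Fix a smooth $\zeta(u)$ with $\zeta=0$ for $u\le\frac14$ and $\zeta'=1$ for $u\ge\frac12$. Then $\int_L\zeta''=1$. For $|\xi|,|\tau|\le r$ define
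$$A_1(u)=\omega^\xi_v(u,1),\qquad A_2(v)=\omega^\xi_u(1,v)+\tau,$$
$$\tilde\omega=\omega^\xi+\tau\zeta(u)-A_1(u)q(v)-A_2(v)q(u).$$
The last two terms are zero outside their respective layers. Since $A_j'$ vanishes at $-1$ and $0$, and $q'(1)=1$, the function $\tilde\omega$ is admissible. It stays in a bounded set as $\kappa\to0$. On $S_1$,
$$\tilde\omega_v=A_1\cos\phi+O(\kappa),\qquad\Delta\tilde\omega=-A_1\beta\sin\phi+O(\kappa),\tag{9}$$
and symmetrically on $S_2$. Outside the layers, $\Delta\tilde\omega=\tau\zeta''$.

Let $\mathcal B$ be the closed convex set of $\mathbf x=(\psi,\xi,\tau)\in C^1_G\times\mathbb R^9\times\mathbb R$ with
$$|\xi|,|\tau|\le r,\qquad\|\psi\|_{C^1(M)}\le\kappa^{1/6},$$
$$|\psi_v|\le\varepsilon\big(\theta(v)+\tfrac15\big)\ \text{on }S_1,\qquad|\psi_u|\le\varepsilon\big(\theta(u)+\tfrac15\big)\ \text{on }S_2.$$
For $\mathbf x\in\mathcal B$, put $\omega=\tilde\omega+\psi$.

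### 6.2. The map

**Data on the walls.** For $j=1,2$, take $\chi=(\chi_1,\dots,\chi_4)$ from Lemma 1 for the real function $p=e^{\omega^0_j}$ and $\mu=1$. The map
$$\mathbb R^4\ni\eta\mapsto\operatorname{Im}\Pi_1(e^{\omega_j+i\eta\cdot\chi})$$
vanishes at $0$. Its differential there is uniformly invertible, because $\omega_j-\omega_j^0=O(r+\kappa^{1/6})$. Adding $i\phi$ to the exponent changes this map by $O(\kappa)$ in $C^2$ near $0$.

By the inverse function theorem there is a unique small $\eta=O(\kappa)$, continuous in $\mathbf x$, such that $\phi_j=\phi+\eta\cdot\chi$ satisfies (6). Put $b_j=\phi_j'$. This function is smooth, vanishes near $0$, equals $\beta$ on $[\frac12,1]$, and is $O(\kappa)$ on $[0,1-\kappa]$.

**Data on the negative axes.** On the upper square, solve (8) with $k(u,1)=A_1$ and $l(0,v)=b_1$, and put $a_1=k(\cdot,0)$. On the right square, solve it with $l(1,v)=A_2$ and $k(u,0)=b_2$, and put $a_2=l(0,\cdot)$.

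Let $\mathcal A$ be the Banach space of pairs of continuous functions on $[-1,0)$ that are $o(|t|^{-2/5})$ at $0$, with norm $\|\cdot\|_{2/5}$. Lemma 4, applied with both exponents, shows that $a(\mathbf x)=(a_1,a_2)$ is a continuous map $\mathcal B\to\mathcal A$.

**The Gauss equation.** Given $\mathbf x\in\mathcal B$ and an *arbitrary* $a\in\mathcal A$, solve (8) on the three squares from the corner $P$. Use the data $a_1,a_2$ on the negative axes and $b_1,b_2$ on the walls. Then $kl=O(|uv|^{-2/5})$ for fixed $\kappa$ and $a$, so $kl\in L^{9/4}$. Put
$$E=kl+\Delta\tilde\omega-\tau\zeta'',\qquad\hat\tau=-\int_LE,\qquad\hat\xi=\xi-d\Theta_0(0)^{-1}\Theta(\omega,k,l).$$
Let $\hat\psi$ be the invariant solution on $M$, with mean zero, of
$$\Delta\hat\psi=-E-\hat\tau\zeta''.$$
The right side has integral zero. Passing to the coordinate $w$ multiplies it by $\frac94|w|$, which keeps it in $L^{9/4}$. Elliptic estimates on $M$ therefore give
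$$\|\hat\psi\|_{C^{1,1/9}(M)}\le C\|E\|_{L^{9/4}}.\tag{10}$$

The map $T(\mathbf x,a)=(\hat\psi,\hat\xi,\hat\tau)$ is continuous. For any $a$, the equation $T(\mathbf x,a)=\mathbf x$ implies $\Delta\omega=-kl$ and $\Theta=0$.

### 6.3. The main estimate

**Lemma 5.** For small $r$ and then small $\kappa$, the point $T(\mathbf x,a(\mathbf x))$ lies in the interior of $\mathcal B$ for every $\mathbf x\in\mathcal B$.

*Proof.* By uniqueness in Lemma 4, $k=A_1$ on $R_1$ and $l=A_2$ on $R_2$. On $S_1$ write $l=\beta+l^\circ$. Since $\nabla\omega$ is bounded there, (8) gives
$$\sup|k|\le C+C\kappa\sup|l^\circ|,\qquad\sup|l^\circ|\le C\sup|k|.$$
Hence $k$ and $l^\circ$ are $O(1)$. By (9) and the definition of $\mathcal B$,
$$k=A_1\sin\phi+e+O(\kappa),\qquad e=-\int_v^1\beta\psi_v\,dv',\qquad|e|\le\varepsilon\Big(\frac{\theta^2}2+\frac\theta5\Big).$$
Therefore
$$E=\beta e+O(1)\quad\text{on }S_1.\tag{11}$$
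The symmetric statements hold on $S_2$.

At $v=1-\kappa$ we have $k=O(\varepsilon)$, and at $u=1-\kappa$ we have $l=O(\varepsilon)$. Apply Lemma 4 to the upper and right squares with the layers removed, and then to the central square. Outside the layers this gives
$$|k|\le C\varepsilon|u|^{-2/5},\qquad|l|\le C\varepsilon|v|^{-2/5},\qquad|E|\le C\varepsilon^2|uv|^{-2/5}.\tag{12}$$
Thus
$$\|E\|_{L^1}=O(\varepsilon),\qquad\|E\|_{L^{9/4}}=O(\varepsilon\kappa^{-5/9})=O(\kappa^{7/36}).$$
It follows that $|\hat\tau|<r$ and, by (10), that $\|\hat\psi\|_{C^1}<\kappa^{1/6}$.

On the diagonal $\omega=\omega^\xi+\psi$, so (12) gives $\Theta=\Theta_0(\xi)+O(\kappa^{1/6})$. Hence $|\hat\xi|=O(r^2+\kappa^{1/6})<r$.

It remains to bound $\hat\psi_v$ on $S_1$, the case of $S_2$ being symmetric. Put $d=1-v$. Even reflection unfolds the part $d<\frac12$ of the upper square to the cylinder $(\mathbb R/2\mathbb Z)\times(-\frac12,\frac12)$. Let $U$ be the convolution of the reflected function $-E\mathbf 1_{S_1}$ with the Green function $\frac1{4\pi}\log(\cosh\pi d-\cos\pi u)$. In terms of the Poisson kernel $\mathsf P_t(u)=t/(\pi(t^2+u^2))$ on ℝ, we have for $d>0$
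$$U_d(\cdot,d)=-\frac12\int_0^\kappa\big(\operatorname{sgn}(d-d')\mathsf P_{|d-d'|}+\mathsf P_{d+d'}\big)*E(\cdot,d')\,dd'.$$

For $d'<d$ the kernel, including the factor $\frac12$, has $L^1$ norm $1$. For $d'>d$ the two Poisson kernels cross at $u^2=d'^2-d^2$, and integration gives
$$\tfrac12\|\mathsf P_{d'+d}-\mathsf P_{d'-d}\|_{L^1}=\tfrac2\pi\arcsin(d/d')\le d/d'.$$
As a function of $d$, the angle $\theta$ is concave and nondecreasing, and vanishes at $0$. Hence $\min(1,d/d')\le\theta(v)/\theta(v')$, where $v'=1-d'$. By (11),
$$|U_v|\le\varepsilon\theta\int_0^{\pi/2}\Big(\frac t2+\frac15\Big)dt+O(\kappa)=\Big(\frac{\pi^2}{16}+\frac\pi{10}\Big)\varepsilon\theta+O(\kappa)\le\varepsilon\theta+O(\kappa).$$

The difference $V=\hat\psi-U$ is even in $d$. Green functions have logarithmic singularities, so on the cylinder $\|V\|_{L^{9/4}}\le C\|E\|_{L^1}=O(\varepsilon)$. By (12), $\|\Delta V\|_{L^{9/4}}=O(\varepsilon^2)$ there. Interior estimates give $\|V\|_{C^{1,1/9}}=O(\varepsilon)$ for $|d|\le\frac14$. Since $V_d=0$ at $d=0$, we obtain on $S_1$
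$$|\hat\psi_v|\le\varepsilon\theta+O(\kappa+\varepsilon\kappa^{1/9})<\varepsilon\big(\theta+\tfrac15\big).\qquad∎$$

### 6.4. A smooth fixed point

Fix $r$ and $\kappa$. By Lemma 4 and (10), there is $R$ such that $\|\hat\psi\|_{C^{1,1/9}}\le R$ whenever $\mathbf x\in\mathcal B$ and $\|a-a(\mathbf x)\|\le1$. The set
$$\mathcal K=\{\mathbf x\in\mathcal B:\|\psi\|_{C^{1,1/9}}\le R\}$$
is nonempty, compact and convex. By Lemma 5 and compactness, there is $\rho\in(0,\varepsilon]$ such that $T(\mathbf x,a)\in\mathcal K$ whenever $\mathbf x\in\mathcal K$ and $\|a-a(\mathbf x)\|\le\rho$.

Smooth pairs that vanish near $0$ and are constant near $-1$ form a dense subspace $\mathcal A_0\subset\mathcal A$. A finite partition of unity on $\mathcal K$ gives a continuous map $a^\sharp:\mathcal K\to\mathcal A_0$ with $\|a^\sharp(\mathbf x)-a(\mathbf x)\|\le\rho$. By Schauder's theorem, $\mathbf x\mapsto T(\mathbf x,a^\sharp(\mathbf x))$ has a fixed point.

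At this fixed point all data on the axes vanish near $P$. By uniqueness in Lemma 4, $k=l=0$ near $P$. The singularity of $\nabla\omega$ therefore plays no role in (8), and $(k,l)$ is the classical continuous solution on all of $L$. Its even extensions across the edges satisfy (8) with the evenly extended data, and those data are smooth.

We now bootstrap on $M^\circ$. We know that $\omega\in C^{1,1/9}$, that $l$ is Lipschitz in $u$, and that $k$ is Lipschitz in $v$. So (8) gives $k,l\in C^{0,1/9}$. If $k,l\in C^{j,1/9}$, then $\Delta\omega=-kl$ gives $\omega\in C^{j+2,1/9}$. The identities
$$k_v=l\omega_v,\qquad k_u=k_u(u,0)+\int_0^v(k\omega_u\omega_v+l\omega_{uv})\,dv'$$
and their analogues for $l$ then give $k,l\in C^{j+1,1/9}$. Thus the solution is smooth, and all hypotheses of Proposition 2 hold.

Since $\rho\le\varepsilon$, the curve $F$ on the diagonal is within $O(r+\kappa^{1/6})$ of the one in Lemma 3(3). For small $r$ and $\kappa$ we therefore have
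$$F_2\not\equiv0\quad\text{on the diagonal}.\tag{13}$$

## 7. Proof of Theorem A

We apply the construction of [KPP]. Take a real $c_0\ne0$ and $c\in\mathbb R^3$. With the quaternions $c_\pm=\pm c_0+c$ and $\lambda_\pm=c_\pm+F$, define on $M$
$$f^\pm=\bar c_\pm F^*c_\pm-\bar c_\pm(D+B)+(D-B)c_\pm-J.$$
By (4), $df^\pm=\bar\lambda_\pm\,dF^*\lambda_\pm$. Since $|\lambda_+|=|\lambda_-|>0$, both maps are immersions, with the same metric $|\lambda_\pm|^4|dF^*|^2$. Their normals are $\lambda_\pm^{-1}N\lambda_\pm$. Dropping the sign, we compute
$$f_{uu}=\bar\lambda F^*_{uu}\lambda+\lambda-\bar\lambda,\qquad f_{vv}=\bar\lambda F^*_{vv}\lambda-\lambda+\bar\lambda,\qquad f_{uv}=\bar\lambda F^*_{uv}\lambda+N\lambda+\bar\lambda N.$$
The second fundamental forms are therefore
$$II^\pm=|\lambda|^2II_{F^*}+2\langle F+c,N\rangle(du^2-dv^2)\pm4c_0\,du\,dv.\tag{14}$$

So both immersions have mean curvature $H=H_{F^*}/|\lambda|^2$. This function vanishes near $P$, but not identically, because no closed surface in ℝ³ is minimal. By (14), $II^+\ne II^-$. Since $H\not\equiv0$, also $II^+\ne-II^-$. Thus $f^\pm$ is a Bonnet pair with non-constant mean curvature.

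**Claim.** For almost every $(c_0,c)$ the following holds. Let $\pi_1,\pi_2:\tilde M\to M$ be smooth coverings by a closed connected surface. If one of $f^\pm\circ\pi_1$ is congruent to one of $f^\pm\circ\pi_2$, then $\pi_1=\pi_2$.

*Proof.* The four immersions $f^\pm\circ\pi_j$ have the same metric. After reflecting one pair if necessary, they have the same non-constant mean curvature. By [LT], the two unordered pairs agree up to congruence. Then (14) gives $\pi_1^*(du\,dv)=\pm\pi_2^*(du\,dv)$.

Hence the two coverings induce the same flat cone metric and the same pair of foliations, and so the same tiling by unit squares. Up to isomorphism there are only countably many triples $(\tilde M,\pi_1,\pi_2)$ with this property, and they do not depend on $(c_0,c)$.

For each triple, equality of the induced metrics says that $(c_0^2+|c+F|^2)e^{-\omega}$ has the same pullback under $\pi_1$ and $\pi_2$. This condition is polynomial in $(c_0,c)$. Either it holds only on a null set, or it holds identically, in which case $F\circ\pi_1=F\circ\pi_2$. After discarding countably many null sets, we may assume the latter.

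Six edges of the tiling leave each cone point. At the far end of the two walls the tangent of $F$ is vertical, and at the far end of the other four it is horizontal. So both coverings send the same two edges to walls. Each covering maps the three squares on one side of these edges onto a copy of $L$. Thus $F\circ\iota=\gamma F$ on $L$, where $\gamma\in G$ and $\iota$ is the identity or the swap $u\leftrightarrow v$.

If $\iota$ is the swap, (7) forces $\gamma$ to act on the horizontal plane by complex conjugation. This contradicts (13). If $\iota$ is the identity, then $\gamma=1$ because $F(L)$ spans ℝ³. So the local isometries $\pi_1,\pi_2$ agree on an open set, and hence everywhere. ∎

For statement 1, apply the Claim to the identity and $\varphi$. For statement 2, suppose that $f^+$ or $f^-$ factors through a non-trivial covering $M\to M'$, and apply the Claim to a non-diagonal component of $M\times_{M'}M$. This proves Theorem A. ∎

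## 8. Proof of Theorem B

We use Witten's spinor argument [W] across a corner, as in Shi and Tam [ST]; compare Miao's rigidity theorem [M].

Let $M$ bound a flat spin 3-manifold, with outward normal $\nu$ and shape operator $A$. Let $\mathsf D$ be the Dirac operator, and let $\psi$ be a spinor that is parallel outside a compact set. The Gauss and Lichnerowicz formulas (see [HMZ]) are
$$\nabla_V\psi=\nabla^M_V\psi+\tfrac12AV\cdot\nu\cdot\psi,\qquad\int\big(|\nabla\psi|^2-|\mathsf D\psi|^2\big)=\int_M\langle\mathcal D\psi,\psi\rangle.\tag{15}$$
Here $\mathcal D=\sum_j\nu\cdot V_j\cdot\nabla_{V_j}$ for an orthonormal tangent frame $V_1,V_2$. This operator is symmetric. It depends only on the metric, the spin structure and the mean curvature of $M$.

Suppose the theorem fails. In each of the two cases we define a spin manifold $\Omega=\Omega^+\cup_M\Omega^-$ and a spinor $\psi_0$.

*(a) $f^-$ is an embedding.* Orient $M$ so that the normal of $f^-$ points into its unbounded side $\Omega^-$. Let $\Omega^+$ be the side of $f^+(M)$, bounded or not, out of which the normal of $f^+$ points. Glue the two in normal coordinates. The result is an oriented 3-manifold, hence spin, with a Lipschitz metric. Let $\psi_0$ be supported in the end of $\Omega^-$, and parallel and nonzero near infinity.

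*(b) $f^-$ is regularly homotopic to $f^+$.* Orient $M$ by the outward normal of $f^+$, and let $\Omega^\pm$ be the inside and outside of $f^+(M)$ in $\Omega=\mathbb R^3$. The two immersions induce the same spin structure. Restricting a nonzero parallel spinor along $f^-$ gives a spinor $\sigma$ on $M$ with
$$\nabla^M_V\sigma=-\tfrac12A^-V\cdot\nu\cdot\sigma,\qquad\mathcal D\sigma=0.$$
Let $\psi_0$ be a smooth extension of $\sigma$ on $\Omega^+$, and zero on $\Omega^-$.

Let $\mathcal H$ be the completion, in the norm $\|\nabla\psi\|_2$, of the continuous, piecewise smooth, compactly supported spinors. By the Sobolev inequality, $\mathcal H\subset L^6$. In both cases the boundary terms (15) from the two sides cancel. Taking derivatives on each side separately, we get
$$\|\mathsf D\psi\|_2=\|\nabla\psi\|_2\qquad\text{for }\psi\in\mathcal H\text{ and for }\psi\in\psi_0+\mathcal H.\tag{16}$$

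In particular $\mathsf D\mathcal H$ is closed in $L^2$. Let $\chi$ be orthogonal to it. Then $\chi$ is a weak solution of $\mathsf D\chi=0$, an elliptic system with Lipschitz leading coefficients and bounded lower-order coefficients. By Friedrichs' lemma, $\chi\in H^1_{\rm loc}$. For cutoff functions $\eta$ tending to $1$ with $\|\nabla\eta\|_\infty\to0$, (16) gives
$$\|\nabla(\eta\chi)\|_2\le\|\nabla\eta\|_\infty\|\chi\|_2\to0.$$
So $\chi$ is parallel and square integrable, and hence zero. Thus $\mathsf D\mathcal H=L^2$.

Choose $\psi\in\psi_0+\mathcal H$ with $\mathsf D\psi=0$. By (16), $\psi$ is parallel on each side. In case (a), it is nonzero and continuous across $M$. In case (b), it vanishes on $\Omega^-$, so its boundary value from $\Omega^+$ is $\sigma$. In both cases the Gauss formula gives $(A^+-A^-)V\cdot\nu\cdot\psi=0$ for all $V$, with $\psi$ nowhere zero on $M$. Hence $A^+=A^-$, so $f^+$ and $f^-$ are congruent, a contradiction. ∎
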